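# Bounds for the Kolmogorov-Sinai Entropy of Hard-Ball Systems at All Densities, from the Dilute Gas to Close Packing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kinetic theory gives the Kolmogorov-Sinai entropy of a hard-ball gas when the gas is dilute. Here we determine its order of magnitude, for hard disks and hard spheres in equilibrium, at every density below close packing. The entropy per particle lies between two fixed multiples of $\nu\,\mathrm{arccosh}(1+v_0/a\nu)$, where $\nu$ is the collision frequency, $v_0$ the thermal velocity and $a$ the diameter. The bounds are proved for the Newtonian dynamics of large systems, without assuming molecular chaos or ergodicity. Near close packing the entropy per particle, and a finite fraction of the Lyapunov exponents, diverge as $(1-n/n_{cp})^{-1/2}$. We end with some open problems.

## I. Introduction

Our aim in this article is to carry the theory of the Kolmogorov-Sinai (KS) entropy of hard-ball systems beyond the dilute gas, through the liquid and the solid, up to close packing.

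For the dilute gas, van Beijeren, Dorfman, Posch and Dellago [1] found

$$h_{KS}/N\approx\tfrac12(d-1)\,\nu\,[-\ln(na^d)+B_d].$$

The kinetic theory behind this formula is developed by van Beijeren, van Zon and Dorfman [2], who list its extension to higher densities as an open problem. Later work by de Wijn, and by de Wijn and van Beijeren [3], improved the estimates of $B_d$. All these calculations assume that colliding particles are uncorrelated and that free paths are much longer than $a$. Both assumptions fail in a dense system. Simulations show that $h_{KS}/N$ grows without bound at close packing [4].

On the rigorous side, Sinai and Chernov [5] studied the entropy of the infinite gas at low density, and Wojtkowski [6] gave lower bounds for finitely many spheres. Chernov [7] reviews these results. We know of no earlier work that fixes the size of $h_{KS}/N$ up to close packing.

Consider $N$ balls of diameter $a$ and mass $m$ in a periodic cube of volume $V=L^d$, in the canonical ensemble. Let $v_0=(k_BT/m)^{1/2}$, let $\nu$ be the mean collision frequency of one ball, and put $\Delta=1-n/n_{cp}$, where $n=N/V$ and $n_{cp}$ is the close-packing density. We prove the following.

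**Main result.** *Let $d=2$ or $3$. There are constants $0<c<C<\infty$, depending only on $d$, such that for every $0<n<n_{cp}$ and all sufficiently large systems of that density,*

$$c\,\nu\,\mathrm{arccosh}\Big(1+\frac{v_0}{a\nu}\Big)\le\frac{h_{KS}}N\le C\,\nu\,\mathrm{arccosh}\Big(1+\frac{v_0}{a\nu}\Big).\tag{1}$$

*In terms of the density, with $\asymp$ denoting equality up to such constants,*

$$\frac{h_{KS}}N\asymp\frac{v_0}{a}\;\frac{na^d\,\ln(2/na^d)}{\sqrt{1-n/n_{cp}}}.\tag{2}$$

We do not determine the sharp constant at close packing. For $d=3$ the proof near close packing uses Hales's computer-assisted solution of the Kepler problem.

Several ingredients have precedents. Square roots of the curvature bound the entropy of geodesic flows [8], and Benettin [9] observed square-root laws in nearly integrable billiards. The determinant inequality of Section III C is a case of Wojtkowski's inequality for monotone symplectic matrices [10]. The estimate $\nu\asymp1/\Delta$, which we need as a lemma, is the prediction of free-volume theory [11]. The principal new step is a lower bound in terms of the number of *first collisions* in a time window. It is extensive in $N$, and it can be estimated from static properties alone.

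The article is arranged as follows. Section II sets up the tangent dynamics. Section III derives upper and lower bounds valid for any $N$, $V$ and $d\ge2$. Section IV estimates the two quantities that enter these bounds. Section V treats the neighborhood of close packing and completes the proof. Section VI contains conclusions and open problems.

## II. The Tangent Dynamics of Hard-Ball Systems

We use units with $a=m=k_BT=1$. The letters $c$ and $C$ denote positive constants that depend only on $d$ and may change from line to line. The volume of the unit ball is $\omega_d$, and $Z_N$ is the volume of the set of allowed configurations. The flow is defined almost everywhere and preserves the ensemble [7].

Suppose balls $i$ and $j$ collide with normal $\hat\sigma$ and incoming relative velocity $\vec g$, and let $\gamma=-\hat\sigma\cdot\vec g>0$. The center-of-mass deviations are unchanged. The collision rule of Ref. [2] for the relative deviations can be written as

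$$\delta\vec r_{ij}'=\mathsf M\,\delta\vec r_{ij},\qquad\delta\vec v_{ij}'=\mathsf M(\delta\vec v_{ij}+\mathsf k\,\delta\vec r_{ij}),\qquad\mathsf k=2\gamma\,\Pi^T\Pi,$$

where $\mathsf M=\mathbf 1-2\hat\sigma\hat\sigma$ and $\Pi=\mathbf 1+\vec g\hat\sigma/\gamma$. The matrix $\mathsf k$ annihilates $\vec g$. Its other eigenvalues are

$$k_1=2|\vec g|^2/\gamma,\qquad k_2=\dots=k_{d-1}=2\gamma,\tag{3}$$

and each is at least $2\gamma$.

We remove the reflections by a change of frame. Let $\mathsf O(t)$ be the orthogonal $dN\times dN$ matrix given by the product of all reflections up to time $t$. Put $y=\mathsf O^T\delta r$ and $p=\mathsf O^T\delta v$. Labeling the collisions by $\alpha$, we obtain

$$\dot y=p,\qquad\dot p=\sum_\alpha\delta(t-t_\alpha)\,\mathsf K_\alpha\,y,\qquad\mathsf K_\alpha=\mathsf F_\alpha^T\mathsf F_\alpha\ge0.\tag{4}$$

Here

$$\mathsf F_\alpha y=(\mathsf k_\alpha/2)^{1/2}\big[(\mathsf Oy)_i-(\mathsf Oy)_j\big],\tag{5}$$

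with $\mathsf O$ evaluated just before the collision. The nonzero eigenvalues of $\mathsf K_\alpha$ are those in Eq. (3).

Collision rates in equilibrium are fluxes through the boundary of configuration space [7]. If $n_2$ is the pair density, then

$$N\nu=\pi^{-1/2}\int d\vec r\int d\hat\sigma\;n_2(\vec r,\vec r+\hat\sigma).\tag{6}$$

Positions and velocities are independent in the ensemble. At every density, therefore, $\gamma$ has the probability density $\frac12\gamma e^{-\gamma^2/4}$ over collisions. The $d-1$ tangential components of $\vec g$ are independent Gaussians of variance 2. The mean values of $\gamma$ and $1/\gamma$ are $\sqrt\pi$ and $\sqrt\pi/2$, so that

$$\Big\langle\sum_jk_j\Big\rangle_{\rm coll}=4\sqrt\pi\,(d-1),\qquad{\rm Prob}_{\rm coll}(\gamma<b)\le b^2/4.\tag{7}$$

Let $\mathsf T(t)$ be the solution matrix of Eq. (4). Let $\lambda_1\ge\dots\ge\lambda_{dN}\ge0$ be the ensemble averages of the upper half of its Lyapunov exponents. By the theorems of Oseledets and Kingman,

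$$\lambda_1+\dots+\lambda_l=\lim_{t\to\infty}t^{-1}\big\langle\ln\|\Lambda^l\mathsf T(t)\|\big\rangle,\tag{8}$$

where $\Lambda^l$ is the $l$th exterior power. The integrability they require follows from Eq. (7). By Pesin's formula for billiards [7], $h_{KS}$ is the sum (8) with $l=dN$.

## III. Bounds for the Kolmogorov-Sinai Entropy at Arbitrary Density

### A. Informal Estimate of the KS Entropy

Take a single degree of freedom obeying Eq. (4), with kicks of strength $k$ at intervals $1/\nu$. Its transfer matrix has trace $2+k/\nu$, so its growth rate is $\nu\,\mathrm{arccosh}(1+k/2\nu)$. This rate is logarithmic for rare kicks and tends to $\sqrt{k\nu}$ for frequent ones.

This suggests Eq. (1), but does not prove it. The matrices $\mathsf K_\alpha$ do not commute, and correlations might concentrate them on a small fraction of the $dN$ directions. The rest of this section deals with these difficulties.

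### B. An Upper Bound in Terms of the Collision Frequency

Use the norm $\kappa|y|^2+|p|^2/\kappa$, with any $\kappa>0$. A flight of duration $t$ is then a shear of strength $\kappa t$ in each of $dN$ orthogonal planes. A collision is a shear of strengths $k_j/\kappa$ in $d-1$ such planes. A shear of strength $x$ has singular values $\exp[\pm\mathrm{arcsinh}(x/2)]$.

The norm in Eq. (8) is submultiplicative, and $\mathrm{arcsinh}$ is concave. With Eq. (7) we find

$$\sum_{i\le l}\lambda_i\le\frac{l\kappa}2+\frac{(d-1)N\nu}2\,\mathrm{arcsinh}\frac{2\sqrt\pi}\kappa.\tag{9}$$

Using $\mathrm{arcsinh}\,x\le x$ and minimizing over $\kappa$ gives

$$\sum_{i\le l}\lambda_i\le\big[2\sqrt\pi\,(d-1)\,l\,N\nu\big]^{1/2}.\tag{10}$$

The upper bound in Eq. (1) follows by taking $l=dN$. For $\nu\le1$ use Eq. (9) with $\kappa=\nu$, and for $\nu\ge1$ use Eq. (10).

### C. A Lower Bound from the Curvature in a Time Window

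Define $\mathsf J(t)$ by $p(t)=\mathsf J(t)p(0)$ for solutions with $y(0)=0$. Since $\det\mathsf J$ is a minor of $\mathsf T$, it is at most $\|\Lambda^{dN}\mathsf T\|$ in absolute value. Integrating Eq. (4) gives

$$y(t_\alpha)=t_\alpha p(0)+\sum_\beta(t_\alpha-t_\beta)_+\mathsf K_\beta y(t_\beta),\qquad p(t)=p(0)+\sum_\alpha\mathsf K_\alpha y(t_\alpha).$$

The first system is triangular with unit determinant, and $t_\alpha-(t_\alpha-t_\beta)_+=\min(t_\alpha,t_\beta)$. Eliminating the $y(t_\alpha)$ and using $\det(\mathbf 1+XY)=\det(\mathbf 1+YX)$, we get a formula of Gelfand-Yaglom type,

$$\det\mathsf J(t)=\det(\mathbf 1+\mathbb G\mathbb K),\qquad\mathbb G_{\alpha\beta}=\min(t_\alpha,t_\beta)\mathbf 1,\qquad\mathbb K_{\alpha\beta}=\delta_{\alpha\beta}\mathsf K_\alpha.\tag{11}$$

Both $\mathbb G$ and $\mathbb K$ are positive semidefinite, so the determinant is an increasing function of each. It therefore cannot increase when kicks are deleted. Nor can it increase when flights are shortened. If a total time $e_\alpha$ is removed before $t_\alpha$, then $\mathbb G$ decreases by the positive semidefinite matrix $\min(e_\alpha,e_\beta)\mathbf 1$.

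Divide time into $q$ periods, each consisting of a pause of length $s$ followed by a window of length $\tau$. Delete the kicks in the pauses, and shorten each window to zero length. In the resulting system, flights of length $s$ alternate with kicks $\mathsf K^{(l)}$, where $\mathsf K^{(l)}$ is the sum of the $\mathsf K_\alpha$ in window $l$. Call its determinant $\det\mathsf J^*$. Then $\det\mathsf J\ge\det\mathsf J^*$.

Now measure time in units of $s$, and regard $y$ and $p$ as matrices with $y(0)=0$ and $p(0)=\mathbf 1$. With $\mathsf U=s\mathsf K^{(l)}$, the map from the middle of one flight to the middle of the next is

$$y'=\mathsf Ay+\mathsf Bp,\qquad p'=\mathsf Uy+\mathsf Ap,\qquad\mathsf A=\mathbf 1+\mathsf U/2,\quad\mathsf B=\mathbf 1+\mathsf U/4.$$

The radius of curvature matrix $\mathsf R=yp^{-1}$ is symmetric and positive. Indeed, flights add a multiple of $\mathbf 1$ to $\mathsf R$, and kicks add $\mathsf U$ to $\mathsf R^{-1}$. In one step, $\det y\,\det p$ is multiplied by

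$$\det(\mathsf A+\mathsf B\mathsf R^{-1})\,\det(\mathsf A+\mathsf U\mathsf R).\tag{12}$$

Define

$$\theta(x)=\mathrm{arccosh}(1+x/2)=2\,\mathrm{arcsinh}(\sqrt x/2).$$

In an eigenbasis of $\mathsf U$ we have $A_j=\cosh\theta_j$ and $B_jU_j=\sinh^2\theta_j$, where $\theta_j=\theta(U_j)$. Expand both determinants in Eq. (12) in principal minors, indexed by sets $S$. Since $\det\mathsf R_{SS}\,\det(\mathsf R^{-1})_{SS}\ge1$, the Cauchy-Schwarz inequality shows that the factor (12) is at least

$$\Big(\sum_S\prod_{j\notin S}\cosh\theta_j\prod_{j\in S}\sinh\theta_j\Big)^2=e^{2\,\mathrm{Tr}\,\theta(\mathsf U)}.$$

We have $\det y\,\det p=\det\mathsf R\,(\det p)^2$. In the middle of the first flight $\mathsf R=\frac12\mathbf 1$, and $q$ steps later $\mathsf R\le(q+\frac12)\mathbf 1$. Hence

$$\ln\det\mathsf J^*\ge\sum_{l=1}^q\mathrm{Tr}\,\theta\big(s\mathsf K^{(l)}\big)-\frac{dN}2\ln(2q+1).$$

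The spectrum of $\mathsf K^{(l)}$ depends only on the motion in window $l$, because earlier reflections act on it by an orthogonal conjugation. By stationarity all terms in the sum have the same average. Letting $q\to\infty$, we obtain

$$h_{KS}\ge\frac{\langle\mathrm{Tr}\,\theta(s\mathsf K_\tau)\rangle}{s+\tau},\qquad\mathsf K_\tau=\sum_{0<t_\alpha<\tau}\mathsf K_\alpha.\tag{13}$$

### D. The Lower Bound in Terms of First Collisions

Call a collision in the window $(0,\tau)$ a *first collision* if at least one of its two balls has not collided earlier in the window. Let $N\mu(\tau)$ be the mean number of first collisions. Clearly

$$\mu(\tau)\le\nu\tau/2.\tag{14}$$

For each first collision $\alpha$ choose such a ball, $i(\alpha)$. These balls are all different. Let $\vec e_{\alpha j}$ be unit eigenvectors of $\mathsf k_\alpha$ belonging to the eigenvalues (3). Let $\xi_{\alpha j}\in\mathbb R^{dN}$ displace ball $i(\alpha)$ by $\vec e_{\alpha j}$ and leave all other balls in place. The vectors $\xi_{\alpha j}$ are orthonormal.

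Consider the square matrix

$$\mathsf S_{\alpha j,\beta j'}=\vec e_{\alpha j}\cdot\mathsf F_\alpha\,\xi_{\beta j'},$$

with the first collisions ordered in time. Ball $i(\beta)$ takes part in no collision before $\beta$. The earlier reflections therefore leave $\xi_{\beta j'}$ unchanged, and $\mathsf F_\alpha\xi_{\beta j'}=0$ whenever $\alpha$ precedes $\beta$. By Eq. (5), $\mathsf S$ is triangular with diagonal entries $\pm(k_{\alpha j}/2)^{1/2}$. This holds however many other collisions occur and however they are correlated.

The matrix $\mathsf S^T\mathsf S$ is at most the compression of $\mathsf K_\tau$ to the span of the $\xi_{\alpha j}$. So $\mathrm{Tr}\,\theta(s\mathsf K_\tau)\ge\mathrm{Tr}\,\theta(s\mathsf S^T\mathsf S)$.

We now use Weyl's inequality [12]. If $\varphi(e^x)$ is increasing and convex in $x$, then the sum of $\varphi$ over the singular values of a matrix is at least its sum over the moduli of the eigenvalues. The function $\varphi(z)=\theta(sz^2)$ qualifies, and we find

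$$\mathrm{Tr}\,\theta(s\mathsf K_\tau)\ge\sum_{\alpha\ {\rm first}}\ \sum_{j=1}^{d-1}\theta(sk_{\alpha j}/2)\ge(d-1)\sum_{\alpha\ {\rm first}}\theta(s\gamma_\alpha).$$

By Eq. (7), the mean number of all collisions in the window with $\gamma<b$ is at most $N\nu\tau b^2/8$. Discarding these, we conclude that for any $s,\tau,b>0$,

$$\frac{h_{KS}}N\ge\frac{d-1}{s+\tau}\Big[\mu(\tau)-\frac{\nu\tau b^2}8\Big]\,\mathrm{arccosh}\Big(1+\frac{sb}2\Big).\tag{15}$$

The choice $s=\tau$ and $b^2=4\mu/\nu\tau$ gives

$$\frac{h_{KS}}N\ge\frac{(d-1)\mu(\tau)}{4\tau}\,\mathrm{arccosh}\Big(1+\sqrt{\mu(\tau)\,\tau/\nu}\,\Big).\tag{16}$$

Suppose that we can find, for large systems, a window with

$$\tau\asymp\Delta/n,\qquad\mu(\tau)\ge c,\qquad\nu\tau\le C.\tag{17}$$

Then Eq. (14) gives $\nu\asymp1/\tau\asymp n/\Delta$. Since $\mathrm{arccosh}(1+x)$ is concave, Eq. (16) becomes the lower bound in Eq. (1), and Eq. (2) follows. It remains to establish Eq. (17) at each density.

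## IV. The Collision Frequency and the Number of First Collisions

Call a pair of balls *aimed* if their free motion from time 0, ignoring all collisions, would make them overlap before time $\tau$. Almost surely two statements hold:

(i) At least one member of an aimed pair collides in the window.

(ii) A collision that is the first for both of its balls involves an aimed pair.

### A. The Dilute Gas

Call an aimed pair isolated if neither member belongs to another aimed pair. Assign to each isolated pair the earliest collision involving one of its members. This collision exists by (i), and it is a first collision. Two isolated pairs cannot be assigned the same collision, since by (ii) its two balls would form another aimed pair. So $N\mu$ is at least the mean number of isolated pairs.

We have $Z_N\le V^2Z_{N-2}$. A lower bound on the probability that $(1,2)$ is an isolated pair is therefore obtained by placing these two balls uniformly in an equilibrium system of the other $N-2$. We require that they do not overlap, that they are aimed, and that they stay clear of all other balls during the free motion.

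The first two conditions confine $\vec r_1-\vec r_2$ to a volume $\omega_{d-1}|\vec g|\tau$, apart from corrections that vanish as $L\to\infty$. Each of the other balls is uniformly distributed, so the last condition fails with probability at most $Cn(1+\tau)(1+|\vec v_1|+|\vec v_2|)$. Consequently

$$\liminf_{N\to\infty}\mu(\tau)\ge\tfrac12\nu_0\tau\,[1-Cn(1+\tau)].\tag{18}$$

Here $\nu_0=n\omega_{d-1}\langle|\vec g|\rangle=nd\omega_d/\sqrt\pi$ is Boltzmann's collision frequency.

In the other direction, $n_2\le N^2Z_{N-2}/Z_N\le N^2(V-N\omega_d)^{-2}$ at low density. Equation (6) then gives

$$\nu\le\nu_0(1-n\omega_d)^{-2}.\tag{19}$$

Thus Eq. (17) holds for all $n$ below some $n_0(d)$, with $\tau$ a small fixed multiple of $1/n$.

As a check, put $\epsilon=1/\ln(1/n)$, and take $\tau=\epsilon/\nu_0$, $s=\epsilon\tau$ and $b=\epsilon$ in Eq. (15). Together with Eq. (9) for $\kappa=\nu$, this gives

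$$h_{KS}/N=\tfrac12(d-1)\,\nu\,\big[\ln(1/n)+O(\ln\ln(1/n))\big].$$

Both bounds therefore reproduce the leading coefficient of Refs. [1,2].

### B. First Collisions from Close Pairs

Consider a pair with separation $\vec r$, where $|\vec r|\le1+\ell$. The event $|\vec g+\vec r/|\vec r||<1/(2+\ell)$ has probability at least $c(2+\ell)^{-d}$. On this event, at the time $t=\min(2\ell,|\vec r|)$,

$$|\vec r+t\vec g|\le|\vec r|-t+t/(2+\ell)<1.$$

The pair is then aimed for $\tau=2\ell$.

The number of first collisions is at least half the number of balls that collide. By (i), if every allowed configuration contains $\chi N$ disjoint pairs with gaps at most $\ell$, then

$$\mu(2\ell)\ge c\,\chi\,(2+\ell)^{-d}.\tag{20}$$

For $n\ge n_0$, divide the system into at most $N/2$ cubes of bounded side. Pairing the centers within each cube gives $\chi=1/4$ with a fixed $\ell$. Hence $\mu(\tau)\ge c$ for a fixed $\tau$ at all $n\ge n_0$.

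### C. The Collision Frequency and the Free Energy

Put $u=1/n$ and $f(u)=\lim N^{-1}\ln(Z_N/N!)$. For $u>u_{cp}=1/n_{cp}$ this limit exists, and it is finite, increasing and concave [13]. The periodic boundary plays no role here, since $Z_N$ lies between its values for ordinary cubes of sides $L-1$ and $L$. With $f'$ the right derivative, we claim that

$$\limsup_{N\to\infty}\nu\le C\,uf'(u).\tag{21}$$

This is a weak form of the virial theorem. It needs an argument because derivatives of $\ln Z_N$ are not known a priori to converge.

We first show that $NZ_{N-1}/Z_N$ stays bounded, using an inequality due to Ginibre [14]. Let $W$ be the volume available for inserting one more ball among $l$ balls. Its mean is $W_l=Z_{l+1}/Z_l$. One insertion removes at most $\omega_d$ from $W$, so

$$W_lW_{l+1}\ge\langle W(W-\omega_d)\rangle\ge W_l(W_l-\omega_d).$$

Thus $W_l\le W_{l+1}+\omega_d$, and $Z_N/Z_{N-J}\le(W_{N-1}+\omega_dJ)^J$.

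Suppose that $W_{N-1}/N\to0$ along a subsequence. Take $J=\lfloor\delta N\rfloor$ and $n'=(1-\delta)n$. Then

$$nf(1/n)-n'f(1/n')\le n\delta\ln\frac{\omega_d\delta}{1-\delta}.$$

For small $\delta$ this is impossible, because the concave function $nf(1/n)$ has finite slopes. The same argument bounds $N^lZ_{N-l}/Z_N$ for each fixed $l$.

Next place $\lfloor L/3\rfloor^d$ test cubes of diameter $1/2$ on a grid of spacing at least 3. Each holds at most one center. For a test cube $B$, let $X$ be the set of centers outside $B$ and within distance 1 of it. Let $\phi_X(r)$ be the volume of the part of $B$ at distance at least $r$ from $X$.

The probability density for finding $X$, together with a center at a given allowed point of $B$, does not depend on that point. Call it $\rho(X)$. If $X$ has $l$ points, then $\rho(X)\le N^{l+1}Z_{N-l-1}/Z_N$. Since $l$ is bounded, $\rho$ is bounded uniformly in $N$.

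Let $A(X)$ be the area of the set of interior points of $B$ at distance exactly 1 from one point of $X$ and farther from the rest. Equation (6) and translation invariance give

$$n|B|\,\nu=\pi^{-1/2}\int dX\,\rho(X)A(X).\tag{22}$$

Now shrink the diameter to $1-\epsilon$, with $\epsilon<1/2$, and call the new configuration volume $Z_N^\epsilon$. Keep only those configurations in which the centers outside the test cubes are still at mutual distance at least 1. The centers inside the test cubes can be integrated independently, so

$$Z_N^\epsilon/Z_N\ge\Big\langle\prod_{B\ {\rm occupied}}\phi_X(1-\epsilon)/\phi_X(1)\Big\rangle.$$

Jensen's inequality yields

$$\frac1\epsilon\ln\frac{Z_N^\epsilon}{Z_N}\ge\lfloor L/3\rfloor^d\int dX\,\rho(X)\,G_\epsilon(X),\qquad G_\epsilon=\frac{\phi_X(1)}\epsilon\ln\frac{\phi_X(1-\epsilon)}{\phi_X(1)},\tag{23}$$

where $G_\epsilon=0$ if $\phi_X(1)=0$.

Shrinking frees a layer of thickness $\epsilon$ along the surface whose area is $A$. Therefore $\liminf_{\epsilon\to0}G_\epsilon\ge A$ for every $X$. Since $A$ is bounded and $G_\epsilon\ge0$, dominated convergence gives $\int dX\,(A-G_\epsilon)_+\to0$. Because $\rho$ is uniformly bounded, we may replace $A$ by $G_\epsilon$ in an upper bound for Eq. (22), with an error that vanishes with $\epsilon$ uniformly in $N$.

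Finally, scaling shows that

$$N^{-1}\ln(Z_N^\epsilon/Z_N)\to f\big(u(1-\epsilon)^{-d}\big)-f(u)+d\ln(1-\epsilon).$$

Let $N\to\infty$ and then $\epsilon\to0$ in Eqs. (22) and (23). This proves Eq. (21).

Since $f'$ is decreasing, Eq. (21) bounds $\nu$ on every range $n_0\le n\le(1-\Delta_0)n_{cp}$ with fixed $\Delta_0>0$. Together with Section IV B, this establishes Eq. (17) on such a range, in any dimension.

## V. The Hard-Ball System near Close Packing

From now on $d=2$ or $3$, so that $u_{cp}=\sqrt3/2$ or $1/\sqrt2$. We take $\Delta\le\Delta_0$, where $\Delta_0$ is a small constant.

### A. The Geometry of Dense Configurations

By a *close packing* we mean the triangular lattice for $d=2$, and any close stacking of hexagonal layers for $d=3$. Each close packing carries a face-to-face tiling with unit edges. The tiles at a site are six triangles, or eight regular tetrahedra and six regular octahedra.

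We use three published facts. They concern saturated packings, that is, packings to which no ball can be added. Each center of such a packing can be given an *excess* $e\ge0$ for which (a) and (b) hold.

(a) The sum of $u_{cp}+e$ over the centers in a ball of radius $r$ is at most $\omega_dr^d+O(r^{d-1})$.

(b) Suppose the excess of a center tends to zero along a sequence of packings. Then, along a subsequence, its nearest neighbors converge to a touching arrangement. This is the regular hexagon for $d=2$, and the face-centered cubic or hexagonal close-packed arrangement for $d=3$.

(c) A packing in which every ball has such a touching arrangement is a close packing.

For $d=2$, $u_{cp}+e$ is the area of the Voronoi cell. This area is minimal only for the regular hexagon [15], and (c) is immediate. For $d=3$, $u_{cp}+e$ is Hales's corrected Voronoi volume. It is a continuous function on the compact space of local configurations called decomposition stars, and it attains its minimum $u_{cp}$ only at the two arrangements in (b). See Section 1 of Ref. [16], in particular Theorem 1.7. Fact (c) is in Section 1.3 of Ref. [17].

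Fix a small $\epsilon$. Call a center $x$ *crystalline* if there is a close packing with a site at $x$, each of whose sites within distance 10 of $x$ lies within $\epsilon$ of a center. The *neighbors* of $x$ are the centers matched to its 6 or 12 adjacent sites. We show that for large $L$ every allowed configuration satisfies

$$\#\{\text{noncrystalline centers}\}\le C\Delta N,\qquad\sum_{x\ {\rm cryst.}}\ \sum_{x'\ {\rm neighbor}}(|x-x'|-1)\le C\Delta N.\tag{24}$$

There are constants $\eta>0$ and $r_0$ such that a center of a saturated packing is crystalline whenever all centers within distance $r_0$ have $e\le\eta$. Otherwise we could take counterexamples with $\eta\to0$ and $r_0\to\infty$, and pass to a locally convergent subsequence. By (b) and (c) its limit would be a close packing, which is a contradiction.

Now saturate the given periodic configuration by adding $N'$ balls per period. By (a), $N'u_{cp}$ plus the mean total excess per period is at most $V-Nu_{cp}=\Delta V$. So at most $C\Delta N$ centers per period are added or have $e>\eta$. Each of these spoils only a bounded number of centers near it. This proves the first inequality in Eq. (24).

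For the second, transfer the tiles at each crystalline center to the matched centers, and call the resulting polytopes cells. All tiles are simplicial polytopes, so a small displacement of the sites preserves the tiling locally. Cells can also be recognized from the distances between their vertices alone. Hence cells belonging to different crystalline centers either coincide or have disjoint interiors.

Near its regular shape, the volume of a triangle, tetrahedron or octahedron is a smooth function of its edge lengths. For the octahedron this follows from the infinitesimal rigidity of convex simplicial polyhedra. At the regular shape all partial derivatives are equal by symmetry, and they are positive by scaling. Every edge has length at least 1. For small $\epsilon$, the volume of a cell therefore exceeds that of its tile by at least $c$ times the sum of its gaps.

Share each cell equally among its vertices. Undeformed tiles give each site exactly $u_{cp}$, so

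$$V\ge\sum_{x\ {\rm cryst.}}\Big[u_{cp}+c\sum_{x'\ {\rm neighbor}}(|x-x'|-1)\Big].$$

Combined with the first inequality in Eq. (24), this proves the second.

It follows that at least half of the balls have a neighbor at a gap of at most $\ell=C\Delta$. Each ball has a bounded number of such neighbors, so there are $cN$ disjoint pairs with gaps at most $\ell$. Equation (20) gives

$$\mu(\tau)\ge c\quad\text{for a window with}\quad\tau\asymp\Delta.\tag{25}$$

### B. The Free Volume and the Collision Frequency

We next show that

$$|f(u)-d\ln\Delta|\le C.\tag{26}$$

For the lower bound, dilate a close-packed lattice by the factor $1+\Delta/2d$. A large cube still contains $N$ of its sites. Each ball may move freely within a distance $\Delta/4d$ of its own site, so $Z_N/N!\ge(c\Delta)^{dN}$.

For the upper bound, call the first coordinate, taken in $[0,L)$, the height. Call a center *free* if it is not crystalline or if its height is less than 2. The number $N_f$ of free centers is at most $C\Delta N+CL^{d-1}$.

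At any other center, the downward unit vector is a nonnegative combination of the edges of one tile. There are at most four such edges, and their mutual inner products are $0$ or $1/2$. The largest coefficient is at least $1/4$. Take the edge with that coefficient, and the $d-1$ edges of the tile at $60^\circ$ to it. These $d$ edges have downward components at least $1/8$, and their determinant has modulus at least $1/\sqrt2$.

For small $\epsilon$, each nonfree center therefore has $d$ lower neighbors whose directions have determinant of modulus at least $1/2$. Call these its parents.

Divide the system into at most $CN$ cubes of diameter less than 1, and label each center by its cube. There are at most $C^N$ ways to specify the occupied cubes, the free centers and the parents. Fix a specification that occurs. Its parent relation has no cycles, because parents are lower than their children.

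By Eq. (24), the indicator function of the configurations with this specification is at most

$$e^{CN}\exp\Big(-\Delta^{-1}\sum\text{gaps to parents}\Big).$$

We integrate this function, retaining the determinant conditions and the positivity of the gaps. Each child is integrated before its parents.

For a nonfree center, use its $d$ distances to its parents as variables. The Jacobian is at least $1/2$, and the map is at most two-to-one. The integral is thus at most $4\Delta^d$. A free center contributes at most 1. Hence

$$Z_N/N!\le C^N\Delta^{d(N-N_f)}.$$

Since $\Delta\ln(1/\Delta)$ is bounded, Eq. (26) follows.

Apply Eq. (26) at $u$ and at $u_1=(u+u_{cp})/2$. Concavity gives $f'(u)\le[f(u)-f(u_1)]/(u-u_1)\le C/\Delta$. Then Eq. (21) shows that

$$\limsup_{N\to\infty}\nu\le C/\Delta.\tag{27}$$

### C. The KS Entropy and the Lyapunov Exponents

Equations (25) and (27) establish Eq. (17) for $\Delta\le\Delta_0$. Section IV covers all remaining densities, so the proof of Eqs. (1) and (2) is complete. Near close packing, in the original units,

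$$\frac{h_{KS}}N\asymp\Big(\frac{v_0\nu}a\Big)^{1/2}\asymp\frac{v_0}{a\sqrt\Delta},\qquad\frac{h_{KS}}{N\nu}\asymp\sqrt\Delta.$$

The same estimates control a finite fraction of the Lyapunov spectrum. Since the exponents are ordered,

$$\frac1{dN}\Big(h_{KS}-\sum_{i\le l}\lambda_i\Big)\le\lambda_l\le\frac1l\sum_{i\le l}\lambda_i.$$

By Eqs. (10) and (27), the partial sum is at most $C(lN/\Delta)^{1/2}$. This is less than $h_{KS}/2$ when $l\le x_0N$, for some constant $x_0(d)>0$. For all such $l$,

$$\frac{c\,v_0}{a\sqrt\Delta}\le\lambda_l\le\Big(\frac Nl\Big)^{1/2}\frac{C\,v_0}{a\sqrt\Delta}.\tag{28}$$

In particular $\lambda_{\lfloor xN\rfloor}\asymp(v_0/a)\Delta^{-1/2}$ for each fixed $0<x\le x_0$, with constants that depend on $x$.

## VI. Conclusions and Open Problems

We have shown that one function of the collision frequency gives the KS entropy per particle of hard disks and spheres, up to constant factors, at all densities. In the dilute gas the entropy per collision grows logarithmically as the density falls. Near close packing it tends to zero as $\sqrt\Delta$, while the entropy per unit time diverges. A ball then undergoes of order $\Delta^{-1/2}$ collisions in the time needed for one e-folding along a finite fraction of the unstable directions.

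Several questions remain open.

1. We have not found the sharp constant at close packing, and our lower constant is not explicit, because it comes from a compactness argument. Equation (10) gives $h_{KS}/N\le[2\sqrt\pi\,d(d-1)\,v_0\nu/a]^{1/2}$. We conjecture that this bound is asymptotically exact. One expects equality if the reflections make the time-averaged curvature isotropic, but proving that seems to require ergodic properties of polyhedral billiards.

2. Our bounds hold for all sufficiently large systems. They do not show that $h_{KS}/N$ converges as $N\to\infty$.

3. For the largest exponent, Eq. (28) gives a lower bound uniform in $N$, but no uniform upper bound. It does not decide whether $\lambda_1$ stays finite in the thermodynamic limit, a question raised in Ref. [2].

4. Section III and Eq. (20) remain valid when the ensemble is restricted to one connected component of configuration space. They give $h_{KS}/N\asymp(v_0\nu/a)^{1/2}$ for any highly compressed state in which a fixed fraction of the balls always have a gap of order $v_0/\nu$. It would be useful to prove this last property for glassy states.

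5. For $d>3$ our estimates cover all densities bounded away from $n_{cp}$. Reaching $n_{cp}$ requires information on the densest packings of the kind expressed by Eq. (24).
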